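# Computing the Least Number of Control States of a DPDA via First-Order Grammars

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that takes a deterministic pushdown automaton accepting by empty stack and computes the least number of control states in any equivalent one. This number is the degree of the language in the hierarchy introduced by Harrison and Havel in 1973. The proof works with first-order grammars, where the degree becomes the least possible arity. It builds on the method of exposing equations between the tails of terms, as used by Jančar for language equivalence.

## 1 Introduction

Control states are a real resource for deterministic pushdown automata (dpda), even when the stack alphabet is unrestricted and $\varepsilon$-moves are allowed. Harrison and Havel [5] defined the *degree* of a prefix-free deterministic context-free language, identified it with the least number of control states needed to accept the language, and showed that all degrees occur. To my knowledge, the literature leaves open whether the degree can be computed. Already degree one, that of simple languages, is recorded as an open case by Friedman [4].

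Regularity of a dpda language was shown decidable by Stearns [11] and Valiant [13]. Equivalence was shown decidable by Sénizergues [10], with later proofs by Stirling [12] and Jančar [7]. The equivalence test confirms that $k$ states suffice whenever they do, since we can try all $k$-state automata. It does not confirm that $k$ states are too few, since there are infinitely many automata to refute. Here we supply this missing half, for all $k$, and conclude that **the degree is computable** (Theorem 17).

We use the framework of [7]. Configurations are terms, rewritten at the root by rules $X(x_1,\dots,x_n)\xrightarrow{a}E$, and the number of control states corresponds to the largest arity $n$. Consider the rules
$$X(x_1,x_2)\xrightarrow{a}X(Bx_1,Cx_2),\qquad X(x_1,x_2)\xrightarrow{b}x_1,\qquad X(x_1,x_2)\xrightarrow{c}x_2,$$
together with $Bx_1\xrightarrow{b}x_1$ and $Cx_1\xrightarrow{c}x_1$. Starting from $X(x_1,x_1)$, two arguments are needed, for two reasons that act together. The pairs of *tails* $(B^jx_1,C^jx_1)$ cannot be produced from a single tail by finitely many fixed contexts. And the *head* $X$ cannot work with its two tails packed into one. Our proof shows that reasons of these two kinds are the only ones, and that they can be verified.

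The idea taken from [7] is the following. If two different heads behave equally on the same tails, then some word exposes an equation, and solving it by a limit substitution removes one tail. This can happen only boundedly often. We use it to compare the given grammar with an *unknown* one: a head of the unknown grammar can be cut back so that it fits above sufficiently independent tails, without gaining arguments, and in only finitely many ways (Lemma 4).

This leads to a criterion for the arity of a grammar to be the least possible. Sections 3 and 4 show that the criterion is sound and complete, and Section 5 shows that it is semidecidable. Appendix 1 relates arities to control states. Appendix 2 proves an algebraic bound used in Section 5.

*Remark.* The closest earlier work in spirit concerns weighted automata over fields. Our finite covers are modelled on the linear hull of Bell and Smertnig [1], which Benalioua, Lhote and Reynier [2] used to minimise registers. The induction on rank in Appendix 2 follows the plan of Hrushovski, Ouaknine, Pouly and Worrell [6]. These works rely on commutativity, so the statements needed here are proved in full.

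## 2 Basic definitions and simple facts

Words are over a finite alphabet of actions, and $w\backslash L=\{v\mid wv\in L\}$.

### Rows and matrices

A *row* over $x_1,\dots,x_n$, where $n\ge1$, is a tuple $E=(L_1,\dots,L_n)$ of pairwise disjoint languages whose union is nonempty and prefix-free. One can picture a possibly infinite tree with actions on the edges and variables at the leaves.

A word of $L_i$ *leads* $E$ to $x_i$. If $L_i\neq\emptyset$ then $x_i$ *occurs* in $E$, and its *depth* is the length of a shortest word of $L_i$. The row with $L_i=\{\varepsilon\}$ is the *variable* $x_i$, and all other rows are *proper*. The *derivative* $w\backslash E=(w\backslash L_1,\dots,w\backslash L_n)$ is defined when one of its components is nonempty.

A *matrix* $M$ of *width* $n$ is a finite nonempty list of rows $M_1,M_2,\dots$ over $x_1,\dots,x_n$. Matrices are multiplied using union and concatenation, so $EM$ arises by substituting $M_i$ for $x_i$ in $E$. We say that $P$ *divides* $M$ if $M=PY$ for some matrix $Y$.

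These products are unambiguous. Reading languages as power series, we can therefore regard them as ordinary matrix products over a skew field $D$, which is recalled in Appendix 2.

**Observation 1.**
1. If $w\backslash E$ is defined then $w\backslash(EM)=(w\backslash E)M$.
2. If $w\backslash(EM)$ is defined and $w\backslash E$ is not, then $w=w'w''$ where $w''\ne\varepsilon$, $w'$ leads $E$ to some $x_i$, and $w\backslash(EM)=w''\backslash M_i$.
3. If $x_i$ occurs in $E$ then $M_i$ is a derivative of $EM$. If $E$ is proper then so is $EM$.

Suppose that every word leading a row of $M$ to a variable has a prefix at which the derivative is a row of $K$. The shortest such prefixes form a matrix $P$ with $M=PK$. We say that $P$ arises by *cutting $M$ at $K$*.

### First-order grammars

A *grammar* has finitely many nonterminals of positive arities, a start nonterminal $S$, and at most one rule $X(x_1,\dots,x_n)\xrightarrow{a}E$ for each nonterminal $X$ and action $a$. Here $E$ is a finite term over the nonterminals and $x_1,\dots,x_n$. Rules are applied at the root of a term. We always assume the *normal form* in which $X(x_1,\dots,x_n)$ can be rewritten to each $x_i$.

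Every finite term then has a row, whose $i$-th language consists of the words rewriting it to $x_i$. We identify terms with their rows, and write $X$ for $X(x_1,\dots,x_n)$. Substitution becomes multiplication, and subterms are derivatives.

Rows of terms, and matrices made of them, are called *algebraic*. With a separate endmarker for each variable, an algebraic row is a dpda language (see Appendix 1). Since dpda language equivalence is decidable [10, 7], *equality of algebraic rows is decidable*. Unless stated otherwise, rows need not be algebraic.

If $S$ is unary then its row is a language $L$. The *arity* of a grammar is the largest arity of its nonterminals, and $\deg L$ is the least arity of a grammar for $L$.

### Exposing equations

Let $H_i$, for $i\in I$, be rows none of which is a variable $x_j$ with $j\in I$. Write the matrix they form as $(A\mid B)$, where $A$ consists of the columns in $I$. No entry of $A$ contains $\varepsilon$. Hence a matrix $Z$ with $Z_i=H_iZ$ for all $i\in I$ satisfies
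$$Z_I=A^*B\,Z_{\mathrm{rest}}.$$
If such a $Z$ exists then $A^*B$ is a matrix in our sense. It arises by substituting the $H_i$ into themselves forever, and we call this a *limit substitution*.

An *equation* is a pair of distinct rows $E,F$. A matrix $Z$ *satisfies* it if $EZ=FZ$.

**Proposition 2** (cf. [7]). For every satisfiable equation $E,F$ there are an index $i$ and a row $H$, in which $x_i$ does not occur, such that every solution $Z$ has $Z_i=HZ$. The row $H$ arises from a derivative of $E$ or $F$ by a limit substitution.

*Proof.* Follow a word on which $E$ and $F$ differ, for as long as both derivatives are defined. We reach two distinct derivatives such that one is a variable, or both are proper and enable different actions. The second case allows no solution. So the derivatives are $x_i$ and some $H'\ne x_i$, and every solution has $Z_i=H'Z$. Apply the limit substitution to $H'$. ∎

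### Types and fullness

A *type* is a family of matrices of the same shape, together with an ultrafilter on its index set. Statements about types are meant to hold almost everywhere (a.e.). In particular, anything chosen from a finite set is a.e. constant. A single matrix is viewed as a constant type.

A type with $m$ rows is *full* if no fixed matrix of width less than $m$ divides it. A set of matrices *has a full type* if some full type takes its values in that set.

**Observation 3.**
1. A set of matrices with $m$ rows has a full type iff it is not covered by the multiples of finitely many matrices of width less than $m$.
2. Let $Z=PY$, where $P$ is a divisor of the type $Z$ of least width. Then all variables occur in $P$, and $Y$ is full.
3. Any sublist of the rows of a full type is full. If a product $ZY$ of types is full then $Z$ is full. A full matrix has at most as many rows as its width.
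4. A full type $Z$ satisfies no equation. Hence $MZ=M'Z$ implies $M=M'$.

Point 1 is the ultrafilter lemma, and Point 4 follows from Proposition 2.

### Cutting a head back

In the next lemma the same type is presented in two ways, and the head $P$ may reach into the tails $Z$.

**Lemma 4.** For each matrix $P$ of width $r$ there is a finite set $\mathrm{Cut}(P)$ of matrices of width at most $r$ with the following property. Let $MZ=PY$, where $M$ is a matrix, $Z$ is a full type and $Y$ is a type. Then $M=P'M'$ for some $P'\in\mathrm{Cut}(P)$, and:

(a) each row of $M'$ is a variable, or a row $G$ such that $GZ$ is a row of $Y$;

(b) if $w$ leads a row of $P'$ to a variable, then $w$ leads the corresponding row of $M$ to a variable, or a prefix of $w$ leads the corresponding row of $P$ to a variable.

Moreover, all variables occur in each $P'\in\mathrm{Cut}(P)$, and $PV=P'K$ for a full matrix $K$ and a matrix $V$. Either $V$ is the identity or it has width less than $r$. Its rows arise from variables and rows of $P$ by derivatives, products and limit substitutions.

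*Proof.* We maintain a sublist $Y'$ of $Y$, a matrix $V$ with $Y=VY'$, and rows $K_i$ with $K_iY'=Z_i$ for $i$ in some set $I$. Initially $V$ is the identity and $I=\emptyset$. A variable $y_j$ of $PV$ is *live* if $Y'_j=G_jZ$ for a fixed row $G_j$, and *dead* otherwise.

Suppose that a word $w$ leads a row of $PV$ to a dead variable without meeting any $K_i$ as a derivative. Take the first such word and row in a fixed enumeration. The derivative by $w$ of the corresponding row of $M$ is undefined, since otherwise the variable would be live. So a prefix $w'$ of $w$ leads that row of $M$ to some $x_i$. The derivative $E$ of the row of $PV$ by $w'$ then satisfies $EY'=Z_i$.

- If $i\notin I$, we add $i$ to $I$ and put $K_i=E$.
- If $i\in I$, then $E,K_i$ is an equation satisfied by $Y'$. We remove one row of $Y'$ by Proposition 2, and substitute for its variable in $V$ and in all the $K_i$.

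There are fewer than $r$ removals. There are at most $r$ additions, since the $K_i$ form a divisor of the full type $Z_I$. The outcome of a round is determined, up to the names of indices, by the previous $V$ and $K_i$ and finitely many choices: the dead variables, the prefix $w'$, and which $K_i$ is used, if any. So the process stops, with one of finitely many outcomes that depend only on $P$.

Now discard those $K_i$ that are variables, noting that such variables are live. Let $K$ list the remaining $K_i$ and the live variables. Cutting $PV$ at $K$ gives $PV=P'K$. Let $M'$ have the row $x_i$ in place of $K_i$ and the row $G_j$ in place of $y_j$. Then
$$MZ=P'KY'=P'M'Z,$$
so $M=P'M'$. Properties (a) and (b) are immediate.

It remains to show that $K$ is full, which also bounds the width of $P'$ by that of $V$. Suppose $K=QW$, where $W$ has fewer rows than $K$. Every live variable is a row of $W$, so the list $W'$ of the other rows has fewer than $|I|$ members. For $i\in I$ we get
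$$Z_i=Q_i\big((G_jZ)_{j\text{ live}},\;W'Y'\big).$$
Since $K_i$ is proper, $Q_i$ is proper or selects a row of $W'$. A limit substitution thus expresses $Z_I$ through $W'Y'$ and the other rows of $Z$. This contradicts the fullness of $Z$.

Finally we delete the variables that do not occur in $P'$, with the corresponding rows of $K$ and $M'$. Let $\mathrm{Cut}(P)$ consist of all $P'$ that arise. ∎

Let $M$ be a type, and let a full type $Z$ be attached to each of its indices. The *compound type* $MZ$ is indexed by pairs. A statement holds for it if, for almost all indices of $M$, it holds a.e. in the attached type.

**Corollary 5.**
1. The least width of a divisor is the same for $M$ and for the compound type $MZ$. In particular, products of full matrices and compound products of full types are full.
2. For each $P$ there are only finitely many $P'$, with all variables occurring, such that $P=P'K$ for a full matrix $K$.

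*Proof.* (1) Every divisor of $M$ divides $MZ$. If $P$ divides $MZ$, then almost every value of $M$ has a divisor in the finite set $\mathrm{Cut}(P)$.

(2) Apply Lemma 4 with $M=P'$, $Z=K$ and $Y$ the identity. By (a), $P'$ arises from a member of $\mathrm{Cut}(P)$ by substituting variables for variables. ∎

### Stack graphs

A *stack graph* is a finite directed graph whose nodes are reachable from an initial node $s_0$. Each node $s$ has a *dimension* $d(s)\ge1$. Each edge $e:s\to s'$ carries a matrix $M_e$ of width $d(s)$ with $d(s')$ rows. For a path $\alpha=e_1\cdots e_j$ we put $M_\alpha=M_{e_j}\cdots M_{e_1}$. Let $\mathcal T_s$ be the set of all $M_\alpha$ for paths from $s_0$ to $s$. We say that $s$ has a full type if $\mathcal T_s$ has one.

The stack graph *of a grammar* has the reachable nonterminals as nodes, with $s_0=S$. Each subterm $Y(F_1,\dots,F_m)$ of the right-hand side of a rule for $X$ gives an edge $X\to Y$ with rows $F_1,\dots,F_m$.

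For a path $\gamma$ from $X$ to $Y$ we have $YM_\gamma=u\backslash X$ for some word $u$, which can be taken nonempty if $\gamma$ is nonempty. In particular $XZ$ is a derivative of $S$ for every $Z\in\mathcal T_X$.

**Observation 6.** Let $\alpha$ be a path ending in $X$, and let $w\backslash(XM_\alpha)$ be proper. Then $\alpha=\alpha'\alpha''$, and there is a path $\gamma$ of length at most $|w|$ from the end of $\alpha'$ to some $Y$, such that
$$w\backslash(XM_{\alpha''})=YM_\gamma.$$
In particular, every proper derivative of $X$ is $YM_\gamma$ for a path $\gamma$ from $X$.

*Proof.* We use induction on $|w|$. A rule for $Y$ with a proper right-hand side extends $\gamma$ by one edge. A rule with right-hand side $x_i$ selects row $i$ of $M_\gamma$. Follow this row backwards along $\gamma$, and then along $\alpha'$, to the first edge $e$ at which it is a proper subterm. Replace $e$ and all later edges by the edge for this subterm. If $e$ was in $\alpha'$, extend $\alpha''$ so that it begins with $e$. ∎

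## 3 Critical nonterminals and soundness

In this section $\mathcal G$ is a grammar for a language $L$, of arity $n\ge2$.

**Definition 7.** Let $X$ be a reachable nonterminal of arity $n$.

- $X$ has a *narrow cut* if $X=NK$, where $N$ is a proper row and $K$ has fewer than $n$ rows.
- $X$ *splits* if it has a narrow cut in which every row of $K$ misses some variable.
- A cycle of the stack graph at $X$ is *growing* if its matrix is full and has a proper row.

We call $X$ *critical* if it has a full type, and either it has no narrow cut, or it has a growing cycle and does not split.

**Proposition 8 (Soundness).** If $\mathcal G$ has a critical nonterminal then $\deg L=n$.

*Proof.* Let $X$ be critical, with a full type $Z$. Suppose that a grammar $\mathcal G'$ for $L$ has arity less than $n$.

Every value of $XZ$ is a derivative of $L$, and thus a term of $\mathcal G'$. Its root nonterminal is a.e. constant, and Lemma 4 gives a narrow cut of $X$. (The head of this cut is proper by (b).) So $X$ has a growing cycle, with matrix $\sigma$. We get a contradiction by showing that $X$ splits.

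After replacing $\sigma$ with a power, there is a set $J\subsetneq\{1,\dots,n\}$ such that $\sigma_i=x_i$ for $i\in J$ and all other rows are proper. Call the variables outside $J$ *moving*. They occur in $\sigma^j$ only at depth at least $j$. Since $\sigma^j$ is full, each of its rows outside $J$ contains a moving variable. Fix $u\neq\varepsilon$ with $u\backslash X=X\sigma$.

*Step 1: following $u^\omega$ in $\mathcal G'$.* Fix a value of $Z$, and run $\mathcal G'$ on $u^\omega$ from a term for $XZ$. As terms are finite, there are infinitely many moments after which the arguments of the current root are never exposed. Two of these moments have the same root $N$ and the same position $u=u'u''$ inside $u$.

Then no prefix of $u''u^\omega$ leads $N$ to a variable, and some word $u''u^{p-1}u'$ with $p\geq 1$ rewrites $N$ to a term with root $N$. We can choose $p$ depending only on $N$ and $u'$. Put $X_1=u'\backslash X$. We see that $N$ divides $X_1\sigma^jZ$ for all large $j$ in some residue class modulo $p$.

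*Step 2: bounding $j$ independently of $Z$.* Choose words $w_i$ leading $N$ to its variables, of length at most $\ell$. Then $N$ divides $X_1\sigma^{\ell+j}Z$ iff this row equals $NY$, where $Y_i=w_i\backslash(X_1\sigma^{\ell+j}Z)$.

By Observation 1, each $Y_i$ is either $F_i\sigma^jZ$ for a fixed row $F_i$, or a derivative of a row of $Z_J$ that does not depend on $j$. So the condition has the form $e\sigma^jZ=c$ over $D$, with $e$ and $c$ independent of $j$.

Along a residue class modulo $p$ we can write this as $e'\tau^iz=0$, where $\tau$ is a square matrix of size $n+1$. The column spans of $\{\tau^{i'}z\mid i'\ge i\}$ descend as $i$ grows, and stay constant from the first repetition on. Hence an equality that holds for all large $i$ holds for $i=n+1$. So $N$ divides $X_1\sigma^jZ$ for some $j\le\ell+(n+2)p$.

*Step 3: removing the tails.* Now $N$, $u'$ and $j$ are a.e. constant. Lemma 4 gives $X_1\sigma^j=N'M'$, where $M'$ has fewer than $n$ rows. By (b), no prefix of $u''u^\omega$ leads $N'$ to a variable. Taking derivatives, we get rows $N_i$ with
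$$X\sigma^i=N_iM'\qquad\text{for all } i>j.$$

*Step 4: splitting $X$.* Take $i>j$ larger than the depth of every variable in every row of $M'$ in which it occurs. Apply Lemma 4 to the last equality, with the full matrix $\sigma^i$ as the tails. We get $X=N''M''$, where $M''$ has fewer than $n$ rows. Each of them is a variable, or a row $G$ such that $G\sigma^i$ is a row of $M'$.

Such a $G$ contains no moving variable, since otherwise $G\sigma^i$ would contain one of depth at least $i$. So every row of $M''$ misses a variable. As $X$ misses none, $N''$ is proper, and $X$ splits. ∎

## 4 Completeness of the criterion

We now show that a grammar without a critical nonterminal can be replaced by one of smaller arity. We first reduce the tails and then the heads.

### Tight refinements

A *refinement* of a stack graph is a stack graph with the following data.

- Each node $t$ lies over an original node $s$, and has a matrix $P_t$ with $d(s)$ rows in which all $d(t)$ variables occur.
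- The initial node lies over $s_0$, and its matrix $P_t$ is the identity.
- For each $t$ over $s$, each original edge $e:s\to s'$ has exactly one lift $t\to t'$, where $t'$ lies over $s'$. Its matrix $C$ satisfies $M_eP_t=P_{t'}C$. There are no other edges.

We identify paths with their lifts, and write $C_\alpha$ for the products in the refinement. Thus $M_\alpha=P_tC_\alpha$ for a path from the initial node to $t$. A refinement is *tight* if each of its nodes has a full type.

**Proposition 9.** Every stack graph has a tight refinement in which

- a node with a full type has a single copy, with $P_t$ the identity, and
- every copy of any other node has smaller dimension than that node.

*Proof.* Call a matrix $P$ *realised* at $s$ if $PZ$ takes values in $\mathcal T_s$ for some full type $Z$. We only consider widths up to the largest dimension in the graph.

Let $s$ have no full type. We claim that there are finitely many realised matrices of width less than $d(s)$, with all variables occurring, such that every realised matrix is divisible by one of them.

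Otherwise there is a type $P$ with realised values that no such matrix divides. Let $Q$ be a divisor of $P$ of least width. Attach to each value of $P$ a type $Z$ realising it. By Corollary 5, $Q$ is also a divisor of least width of the compound type $PZ$, whose values lie in $\mathcal T_s$. So $Q$ is realised, by Observation 3(2). Its width is less than $d(s)$, since $s$ has no full type. This contradiction proves the claim.

Take these finitely many matrices as the copies of $s$. At a node with a full type take just the identity, which is realised. If $P$ is realised at $s$ and $e:s\to s'$, then $M_eP$ is realised at $s'$, so every edge can be lifted.

Delete unreachable nodes and repeat the construction. Each round lowers the largest dimension of a node without a full type, so we end with a tight refinement. ∎

### Regular compositions

Let $\mathcal N$ be a finite set of proper rows. A row is *$\mathcal N$-regular* if it belongs to a finite set $\mathcal F$ of rows in which every proper member is $NY$, with $N\in\mathcal N$ and all rows of $Y$ in $\mathcal F$. A row is *good* if all its derivatives are $\mathcal N$-regular.

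Both classes are closed under products and limit substitutions. For regularity, substitute into the witnessing sets. For goodness, use Observation 1 as well.

The *closure* of a set of proper rows arises by repeatedly adding the proper members of $\mathrm{Cut}(N)$, for each member $N$.

**Proposition 10.** Let $\mathcal N$ be the closure of a finite set $\mathcal N_0$ of proper rows of width at most $k$.
1. $\mathcal N$ is finite.
2. If $K$ is full and $EK$ is $\mathcal N$-regular, then so is $E$. The same holds for goodness.
3. If all rows in $\mathcal N_0$ are good, then every good row of width at most $k$ is a term of a grammar of arity at most $k$.

*Proof.* (1) Starting from one row, the steps in which $V$ is the identity yield only finitely many rows, by Corollary 5. Any other step lowers the width. The claim follows by induction on the width.

(2) Let $\mathcal F$ witness that $EK$ is regular. The set $\mathcal F'$ consisting of the variables and of all $G$ with $GK\in\mathcal F$ is finite, by Observation 3(4). For a proper $G\in\mathcal F'$ we have $GK=NY$, with $N\in\mathcal N$ and the rows of $Y$ in $\mathcal F$. Lemma 4 gives $G=N'M'$, with $N'\in\mathcal N$ and the rows of $M'$ in $\mathcal F'$. So $\mathcal F'$ is a witness for $E$. For goodness, apply this to each derivative of $E$.

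(3) Let $N$ be good and $N'\in\mathrm{Cut}(N)$. In $NV=N'K$ the rows of $V$ are good, so $N'$ is good by (2). Thus all of $\mathcal N$ is good.

Choose witnessing sets for the given row and for every defined $a\backslash N$, where $a$ is an action and $N\in\mathcal N$. Take as nonterminals the members of $\mathcal N$ and the proper members of these sets, dropping variables that do not occur. Each $a\backslash N$ is then a finite term. For a member $F=NY$ of a witnessing set, $a\backslash F=(a\backslash N)Y$ is a finite term too. These terms are the right-hand sides of the rules. ∎

### Lowering the arity

Take a grammar, with a start nonterminal of any arity, and refine its stack graph by Proposition 9. For $t$ over $X$ put $R_t=XP_t$.

The *rows belonging to $t$* are $R_t$ and the proper rows of the matrices $C$ on edges leaving $t$. All of them are derivatives of $R_t$, because $P_{t'}C=M_eP_t$ and the rows of $M_e$ are derivatives of $X$.

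**Proposition 11.** Let $\mathcal N$ be the closure of a finite set of proper rows. If all rows belonging to the nodes are $\mathcal N$-regular, then they are all good.

*Proof.* Let $G=w\backslash R_t$ be proper. Take a full type $C_\alpha$ indexed by paths $\alpha$ from the initial node to $t$. Apply Observation 6 to each $\alpha$. Multiply the resulting equality on the right by $P_{t'}$, where $t'$ is the end of $\alpha'$. We get
$$G\,C_{\alpha''}=R_{t''}C_\gamma,$$
where $\gamma$ is a path from $t'$ to $t''$ of length at most $|w|$. The right-hand side is therefore a.e. a fixed $\mathcal N$-regular row $F$.

The rows of $C_{\alpha''}$ at the variables occurring in $G$ are derivatives of $F$ by fixed words. So they form a fixed matrix $K$. The type $KC_{\alpha'}$ is a sublist of $C_\alpha$, and hence $K$ is full. Dropping the unused variables of $G$, we have $GK=F$. So $G$ is $\mathcal N$-regular by Proposition 10(2). ∎

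**Corollary 12.** A stack graph with algebraic matrices has a tight refinement, as in Proposition 9, in which all matrices $P_t$ and $C$ are algebraic.

*Proof.* Extend a grammar for the given matrices by a fresh nonterminal $[s]$ of arity $d(s)$ for each node $s$. Using fresh actions, add the rules $[s]\xrightarrow{e}[s'](M_e)$ and $[s]\xrightarrow{i}x_i$, and start from $[s_0]$.

Refine the stack graph of this grammar. The part lying over the nonterminals $[s]$ is a tight refinement of the given graph. Let $\mathcal N$ be the closure of the set of all rows belonging to nodes. By Propositions 11 and 10(3), each $R_t$ is algebraic. The rows of $P_t$ and $C$ are derivatives of $R_t$. ∎

**Lemma 13 (Completeness).** If a grammar for $L$ has arity $n\geq2$ and no critical nonterminal, then $\deg L<n$.

*Proof.* The nodes of dimension $n$ in the refinement are exactly the $n$-ary nonterminals with a full type. Let $X$ be one of them.

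We claim that there is a finite set $\mathcal K$ of matrices, each with fewer than $n$ rows, such that every proper derivative of $X$ is $NK$ with $N$ proper and $K\in\mathcal K$.

Write the derivative as $YM_\gamma$. Let $\gamma_0$ be the longest initial part of $\gamma$ in which every edge has a full $n\times n$ matrix and starts at a node without a growing cycle. Cycles inside $\gamma_0$ have permutation matrices, so there are only finitely many possible $M_{\gamma_0}$. The end $Y_0$ of $\gamma_0$ has a full type, by Corollary 5, and it is not critical. There are three cases.

- $Y_0$ has a growing cycle. Then it splits as $Y_0=NK$. A proper derivative of $Y_0$ is $N'K$ with $N'$ proper, or it misses a variable. We use $KM_{\gamma_0}$ in the first case, and $n-1$ rows of $M_{\gamma_0}$ in the second.
- $\gamma=\gamma_0$. We use $KM_{\gamma_0}$, for a fixed narrow cut $Y_0=NK$.
- The next edge has a matrix $PK$, where $K$ has fewer than $n$ rows. We use $KM_{\gamma_0}$.

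This proves the claim. By Observation 3(2) we may assume that all members of $\mathcal K$ are full.

Let $\mathcal F$ consist of the variables, the rows belonging to the node $X$, and those rows of members of $\mathcal K$ that are derivatives of $X$. For each proper $F\in\mathcal F$ choose $F=NK$ by the claim, and delete the unused rows of $K$. Then $K$ is still full, and its rows lie in $\mathcal F$. Let $\mathcal N_1$ collect these rows $N$, over all $X$.

Let $\mathcal N_0$ consist of $\mathcal N_1$ and the rows belonging to nodes of dimension less than $n$, and let $\mathcal N$ be its closure. All these rows have width less than $n$.

The sets $\mathcal F$ show that the rows belonging to nodes of dimension $n$ are $\mathcal N$-regular. So the rows belonging to all nodes are good, by Proposition 11. In particular $L$ and all members of the sets $\mathcal F$ are good. By Proposition 10(2), the members of $\mathcal N_1$ are good. Proposition 10(3) now gives a grammar for $L$ of arity less than $n$. ∎

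## 5 Semidecidability of the criterion

### Cuts

**Proposition 14.** It is semidecidable whether an algebraic matrix is full, whether a nonterminal has no narrow cut, and whether a nonterminal does not split.

*Proof.* Consider the directed graph whose vertices are rows and whose edges are $E\to a\backslash E$. For a set $A$ of rows, every member of $A$ has the form $NK$ iff the rows of $K$ meet all paths from $A$ to the variables. This follows by cutting at $K$.

By Menger's theorem, which holds in infinite digraphs for finite $m$, no such $K$ has fewer than $m$ rows iff there are $m$ vertex-disjoint finite paths from $A$ to the variables. For algebraic rows we can enumerate paths and check disjointness.

For fullness, take as $A$ the rows of the matrix. For narrow cuts of $X$, take the rows $a\backslash X$. For splitting, take the rows that miss a variable and have the form $a\backslash E$, where $E$ is a derivative of $X$ that misses none. ∎

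Hence the existence of a growing cycle is semidecidable too. What remains is the existence of a full type.

### Equations

Call a set of matrices *free* if it is not covered by the solutions of finitely many equations. A set with a full type is free, by Observation 3(4).

**Proposition 15.** For a stack graph with algebraic matrices, it is semidecidable whether $\mathcal T_s$ is free.

*Proof.* Let $\mathcal T$ be a nonempty set of matrices of the same shape. Call a word $v$ *closing for $i$* if there is $j\neq i$ such that $v\backslash Z_i=Z_j$ for all $Z\in\mathcal T$. The members of $\mathcal T$ satisfy a common equation iff the following holds for some $i$:

> for every $Z\in\mathcal T$, every word leading $Z_i$ to a variable has a prefix that is closing for $i$.

One direction is Proposition 2. For the other, the closing words with no shorter closing prefix form a row $H\ne x_i$ with $Z_i=HZ$ throughout $\mathcal T$.

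So the absence of a common equation is witnessed by finitely many members and words. For algebraic matrices, such a witness can be checked.

Corollary 22 in Appendix 2 gives a computable number $h$ such that $\mathcal T_s$, if it is not free, is covered by $h$ equations. By König's lemma, $\mathcal T_s$ is therefore free iff it has a finite subset in which every partition into at most $h$ classes has a class without a common equation. This is semidecidable. ∎

### Full types

Freeness does not imply the existence of a full type. For example, the single matrix with rows $ax_1$ and $bx_1$ satisfies no equation, but it has width one. We bridge the gap by induction on the number of rows that can change.

A stack graph has *level at most $m$* if, for $p=d(s_0)$, all dimensions lie between $p$ and $p+m$, and the first $p$ rows of every edge matrix are $x_1,\dots,x_p$. These rows and variables are the *parameters*.

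**Proposition 16.** Given $m$, a stack graph of level at most $m$ with algebraic matrices, a node $s$ and an algebraic matrix $E$, it is semidecidable whether $E\mathcal T_s$ has a full type.

*Proof.* We use induction on $m$. Call a path *guarded* if all non-parameter rows of its matrix are proper.

We search for an algebraic refinement of level at most $m$, with a node $t$ over $s$ such that $EP_t$ is full. We also require the following at every node $t$ of the refinement.

**(A)** $\mathcal T_t$ is free.

**(B)** If $d(t)>p$, then there are an edge $e$ and a non-parameter index $j$ such that the following set has a full type: the matrices $C_{e\beta}$ of all guarded paths $e\beta$ ending in $t$ for which $x_j$ is a row of $C_\beta$.

*The conditions are semidecidable.* Being a refinement can be checked by equality tests. Propositions 14 and 15 handle the fullness of $EP_t$ and condition (A). Condition (B) is void when $m=0$.

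For $m>0$, condition (B) reduces to instances of level at most $m-1$. Take all variables at the source of $e$ as the new parameters. Along $\beta$, row $j$ of $C_e$ is only copied from one position to the next. We record its current position in the node, remove this position from the matrices, and substitute the fixed row $(C_e)_j$ wherever it is used. At most $m-1$ non-parameter rows remain.

We also record in the node which rows are variables, which determines guardedness. An output matrix restores the removed row and drops the extra parameters. The set in (B) is thus a finite union of sets covered by the induction hypothesis. A finite union has a full type iff one of its parts has one.

*The search succeeds if $E\mathcal T_s$ has a full type.* Take the tight refinement from Corollary 12. The first $p$ rows of each $P_t$ are distinct variables, so after renumbering variables the level is at most $m$.

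The paths of the full type end a.e. in a single node $t$. Then $EP_tC_\alpha$ is full, and so is $EP_t$. Condition (A) follows from tightness.

For (B), take a full type of paths to a node $t$ with $d(t)>p$. Almost all of them are guarded, since a non-parameter row that is a variable would repeat a parameter row. Let $e\beta$ be the shortest guarded final segment. Some non-parameter row of $C_\beta$ is a variable $x_j$, and $x_j$ is not a parameter because $e\beta$ is guarded. The pair $e,j$ is a.e. constant, and the type $C_{e\beta}$ is full by Observation 3(3).

*A successful search is correct.* By Corollary 5 it suffices to show that (A) and (B) imply tightness. Suppose that $\mathcal T_t$ is covered by the multiples of a finite set $\mathcal P$ of matrices of width less than $d(t)$. We may assume that in each of them every variable is reached from some row by a word of length at most $\ell$.

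Apply (B) at $t$, then at the source of the resulting edge $e$, and so on, $\ell$ times. The compound product of the types obtained is full. If we meet a node of dimension $p$ on the way, we stop. Its set of matrices consists of the identity, so the product obtained so far is a full type in $\mathcal T_t$, a contradiction.

Otherwise the product consists of matrices of paths from some node $t'$ to $t$, each made of $\ell$ guarded segments. Choose a value $M$ that no member of $\mathcal P$ divides. Non-parameter variables have depth at least $\ell$ in $M$.

For every $Z\in\mathcal T_{t'}$ we have $MZ=PY$ for some $P\in\mathcal P$. The rows of $Y$ are derivatives of rows of $MZ$ by fixed words of length at most $\ell$. These words are too short to pass through a non-parameter variable of $M$. They cannot pass through a parameter either, because the corresponding row of $Z$ is a variable.

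Hence $Y=M_PZ$ for a matrix $M_P$ that depends only on $M$ and $P$. So $MZ=PM_PZ$, while $M\ne PM_P$. Finitely many equations therefore cover $\mathcal T_{t'}$, contradicting (A). ∎

Proposition 16 applies to the stack graph of any grammar for a language. We add a parameter row to all its nodes, add a new initial node of dimension one with an edge $(x_1,x_1)$ to $S$, and let $E$ delete the added row. So criticality is semidecidable, and the main result follows.

**Theorem 17.** Given a dpda accepting a language $L$ by empty stack, one can compute the least number of control states of a dpda accepting $L$ by empty stack, together with a dpda attaining it.

*Proof.* The cases $L=\emptyset$ and $L=\{\varepsilon\}$ can be detected and need one state. Otherwise the number sought is $\deg L$, by Appendix 1.

Enumerate all grammars, and keep those for $L$ by testing equivalence. In parallel, run the semidecision procedure for criticality on their nonterminals. Stop at the first grammar that has arity one or is found to have a critical nonterminal.

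Its arity is $\deg L$, by Proposition 8. The search terminates, because a grammar of least arity qualifies, by Lemma 13. Appendix 1 turns the grammar into the required dpda. ∎

### Conclusions

Membership in each level of the Harrison–Havel hierarchy is decidable, uniformly in the level. Exposing equations, which decides equivalence within one grammar, also suffices to compare a grammar with all grammars of smaller arity, once it is combined with the bound of Appendix 2. The algorithm relies on enumeration and compactness, and no complexity bound is claimed.

## References

[1] J. P. Bell, D. Smertnig. Computing the linear hull: Deciding Deterministic? and Unambiguous? for weighted automata over fields. LICS 2023.

[2] Y. I. Benalioua, N. Lhote, P.-A. Reynier. Minimizing cost register automata over a field. MFCS 2024.

[3] P. M. Cohn. *Skew Fields: Theory of General Division Rings*. Cambridge University Press, 1995.

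[4] E. P. Friedman. Simple context-free languages and free monadic recursion schemes. *Math. Systems Theory* 11, 1977.

[5] M. A. Harrison, I. M. Havel. Strict deterministic grammars. *J. Comput. System Sci.* 7, 1973.

[6] E. Hrushovski, J. Ouaknine, A. Pouly, J. Worrell. Polynomial invariants for affine programs. LICS 2018.

[7] P. Jančar. A short decidability proof for DPDA language equivalence via first-order grammars. arXiv:1010.4760.

[8] J. Dieudonné. Les déterminants sur un corps non commutatif. *Bull. Soc. Math. France* 71, 1943.

[9] B. H. Neumann. On ordered division rings. *Trans. Amer. Math. Soc.* 66, 1949.

[10] G. Sénizergues. L(A)=L(B)? Decidability results from complete formal systems. *Theoret. Comput. Sci.* 251, 2001.

[11] R. E. Stearns. A regularity test for pushdown machines. *Inform. and Control* 11, 1967.

[12] C. Stirling. Decidability of DPDA equivalence. *Theoret. Comput. Sci.* 255, 2001.

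[13] L. G. Valiant. Regularity and related problems for deterministic pushdown automata. *J. ACM* 22, 1975.

[14] M. Vaughan-Lee, E. I. Zel'manov. Bounds in the restricted Burnside problem. *J. Austral. Math. Soc. Ser. A* 67, 1999.

## Appendix 1. Control states and arities

In a dpda, each pair of a state and a top stack symbol has either a single $\varepsilon$-rule, or at most one rule for each action. A word is accepted if reading it empties the stack. The following holds both with and without the further requirement that the last state is accepting.

**Proposition 18.** A language $L\notin\{\emptyset,\{\varepsilon\}\}$ is accepted by a dpda with at most $k$ states iff it has a grammar of arity at most $k$. The passage from a grammar to a dpda is effective.

*Proof.* Let the states be $q_1,\dots,q_k$. For a configuration $q\gamma$, let $[q\gamma]$ be the tuple whose $i$-th language consists of the words that empty the stack in state $q_i$. By determinism it is a row, unless all its components are empty. We have
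$$[qA\gamma]=[qA]\cdot([q_i\gamma])_{i\le k},$$
and each defined $a\backslash[qA]$ is some $[q'\gamma']$.

Take as nonterminals all proper rows that arise from the tuples $[qA]$ by emptying some components, and drop the variables that do not occur. By induction on $|\gamma|$, every row that arises from $[q\gamma]$ by emptying components is a finite term over these nonterminals. This gives the rules. The language $L$ arises from such a term by identifying all variables, and we add a unary start nonterminal for it.

Conversely, take a grammar of arity at most $k$. Use the states $1,\dots,k$. As stack symbols use the tuple $(S(x_1))$ and all tuples of at most $k$ subterms of right-hand sides. In state $i$, the automaton inspects component $i$ of the top symbol.

- If it is $x_j$, the automaton pops by an $\varepsilon$-move and enters state $j$.
- If it is $Y(F_1,\dots,F_m)$ and $Y\xrightarrow{a}E$, then on reading $a$ the automaton replaces the top symbol with $(F_1,\dots,F_m)$, pushes $(E)$, and enters state 1.

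A configuration with state $i$ and stack $A_1\cdots A_j$ then represents row $i$ of the product $A_1\cdots A_j$. We start in state 1 with the stack $(S(x_1))$. ∎

## Appendix 2. A bound on the number of equations

We use three published facts.

- Order the free group on the actions first by total exponent sum and then by a two-sided invariant order. The series with well-ordered support and coefficients in a field form a skew field [9, 3]. With rational coefficients this is our $D$, and it contains all languages. Taking the leading coefficient is multiplicative.
- Invertible matrices over a skew field have a multiplicative determinant, with values in the abelianised multiplicative group [8].
- There is a computable function $b$ such that every finite group with $p$ generators and exponent dividing $q$ has order at most $b(p,q)$ [14]. Hence the free group on $p$ generators has a largest finite quotient $B(p,q)$ of exponent dividing $q$.

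Columns form right vector spaces over $D$. Fix $n$ and, with Euler's function $\varphi$, put
$$q=n!\cdot\mathrm{lcm}\{j\mid\varphi(j)\le n^2\}.$$

**Lemma 19.** Let $\sigma\in GL_r(D)$, where $r\le n$. If a subspace $W$ satisfies $\sigma^mW=W$ for some $m\geq1$, then $\sigma^qW=W$.

*Proof.* Extend the coefficients by the $m$-th roots of unity. For each such root $\zeta$, let $V_\zeta$ be the column space with the operator $\zeta\sigma$. For a composition factor $U$ of $V_1$, let $\delta(U)$ be the leading coefficient of the determinant of $\sigma$ on $U$.

The Galois group acts coefficientwise and fixes $\sigma$. By the Jordan–Hölder theorem it permutes the at most $n$ values $\delta(U)$. So each has degree at most $n$ over $\mathbb Q$.

Suppose that $V_\zeta$ and $V_{\zeta'}$ share a composition factor. Then $(\zeta/\zeta')^{\dim U}=\delta(U')/\delta(U)$ for some factors $U,U'$ of $V_1$. This root of unity has degree at most $n^2$, and so $(\zeta/\zeta')^q=1$.

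Put $k=\gcd(m,q)$. Consider the invariant subspace of $\bigoplus_\zeta V_\zeta$ spanned by the vectors $((\zeta\sigma)^jw)_\zeta$, for $w\in W$ and $0\le j<m$. Its dimension is at most $m\dim W$.

Summands from different cosets of the $k$-th roots of unity share no composition factor. The subspace is therefore the direct sum of its $m/k$ projections to these cosets. By the invertibility of the Vandermonde matrix, each projection has dimension $k\dim W^*$, where $W^*=\sum_i\sigma^{ki}W$. Hence $W^*=W$, and $\sigma^kW=W$. ∎

For a row vector $e$ and a column vector $z$ over $D$, call $\{M\in D^{n\times n}\mid eMz=0\}$ a *basic set*. For a set $A$ of matrices we use the following notions.

- Its *hull* $\overline A$ is the intersection of the basic sets containing it.
- It is *irreducible* if it is nonempty and every finite cover of it by basic sets has a member containing it.
- A subset is *dense* in an irreducible $A$ if it is not covered by finitely many basic sets none of which contains $A$. Such a subset is irreducible and has the same hull.

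We have $\overline A\,\overline B\subseteq\overline{AB}$.

Let $x_1,\dots,x_m$ range over irreducible sets. Consider finitely many conditions $e\pi z\ne0$, where each $\pi$ is a product of fixed matrices and of distinct $x_i$. If each condition is satisfiable, then they are jointly satisfiable: fix the $x_i$ one at a time, keeping every condition satisfiable. In particular, products of irreducible sets are irreducible.

Now let $\Gamma_1,\dots,\Gamma_p$ be irreducible sets of matrices that map a subspace $V$ bijectively onto itself. Group words in their members act on $V$. Sending the members of $\Gamma_i$ to the $i$-th generator gives each word a *class* in $B(p,q)$. Let $S_c$ be the set of matrix products of positive words of class $c$.

**Lemma 20.** Suppose that $S_c$ is covered by finitely many basic sets $e_iMz_i=0$ with $z_i\in V$. Then there is $i$ such that $e_i\gamma z_i=0$ for all group words $\gamma$ of class $c$.

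*Proof.* First let a subspace $W\subseteq V$ have a finite orbit. By irreducibility, all members of one $\Gamma_i$ act on this orbit in the same way. The resulting finite group has $p$ generators, and its exponent divides $q$ by Lemma 19. So $\gamma W$ depends only on the class of $\gamma$.

Let $z=(z_i)_i$, with the diagonal action. Finite unions of subspaces satisfy the descending chain condition, so there is a least one, $\mathcal X$, containing the images of $z$ under positive words. Each generator maps $\mathcal X$ into itself, hence onto itself, and so permutes its maximal subspaces.

The words of trivial class that fix all these subspaces form a normal subgroup $G_0$ of finite index in the group of all words. Every coset $\kappa$ contains a positive word. Let $X_0$ be a maximal subspace containing $z$.

The images of $z$ under the positive words in $\kappa$ lie in $\kappa X_0$. They are not covered by finitely many proper subspaces of $\kappa X_0$. This holds for some $\kappa$ by the minimality of $\mathcal X$, and then for all $\kappa$ by translation.

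Take $\kappa$ of class $c$. One of the given equalities must then hold throughout $\kappa X_0$. So some $e_i$ annihilates $\kappa W$, where $W$ is the span of $G_0z_i$. As $W$ has a finite orbit, $\gamma z_i\in\kappa W$ for every $\gamma$ of class $c$. ∎

**Proposition 21.** A monoid generated by $p$ matrices in $D^{n\times n}$ is covered by the hulls of at most $h(n,p)$ of its irreducible subsets, where $h$ is computable.

*Proof.* We prove the following by induction on $r$. If $A_1,\dots,A_p$ are irreducible sets of matrices of rank at most $r$, then the monoid they generate has a list of irreducible subsets, of computably bounded length, such that every product $A_{i_1}\cdots A_{i_m}$ lies in the hull of one of them. The proposition is the case $r=n$, with singleton sets. The case $r=0$ is trivial.

Call a pair $(i,j)$ *low* if the products of rank less than $r$ are dense in $A_iA_j$. Otherwise call it *high*. For a high pair there are finitely many satisfiable conditions $exyz\neq0$ on $x\in A_i$ and $y\in A_j$ that together force $xy$ to have rank $r$. Call $x,y$ *compatible* if they meet these conditions. A product of two or more factors in which all neighbours are compatible has rank $r$.

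First consider sequences of indices that stay inside one strongly connected component of the graph of high pairs, where the component has an edge. Fix an index $o$ in it. For each $i$ in it, fix nonempty walks from $o$ to $i$ and back.

By joint satisfiability we can choose $a\in A_o$, and products $u_i,v_i$ along the interiors of these walks, so that all neighbours in $au_i\,x\,v_ia$ are compatible for some $x\in A_i$. Call such $x$ *admissible*. For admissible $x\in A_i$, and for admissible $y\in A_j$ with $x,y$ compatible, put
$$g(x)=au_ixv_i,\qquad g(x,y)=au_ixyv_j.$$
These matrices map $V=\operatorname{im}a$ bijectively onto itself. They form at most $p+p^2$ irreducible sets, to which we apply Lemma 20.

The maps $xv_i:V\to\operatorname{im}x$ and $au_i:\operatorname{im}x\to V$ are bijections, so $x=xv_i\,g(x)^{-1}au_ix$. For admissible $x_1,\dots,x_m$ with compatible neighbours, this yields
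$$x_1\cdots x_m=x_1v_{i_1}\,\gamma\,au_{i_m}x_m,$$
where
$$\gamma=g(x_1)^{-1}g(x_1,x_2)\,g(x_2)^{-1}\cdots g(x_{m-1},x_m)\,g(x_m)^{-1}.$$

The class $c$ of $\gamma$ depends only on the indices. By Lemma 20, the set $S_ca$ is irreducible and its hull contains $\gamma a$. The products just considered are dense in $A_{i_1}\cdots A_{i_m}$. So this whole set lies in the hull of the irreducible set
$$A_{i_1}v_{i_1}\,S_ca\,u_{i_m}A_{i_m}.$$
There are at most $p^2\,b(p+p^2,q)$ sets of this form.

A walk along high pairs visits at most $p$ components. Taking products, we get a computably bounded list of irreducible sets $H$ that handles all sequences without a low pair of neighbours, including the empty sequence.

An arbitrary sequence consists of such sequences separated by disjoint low pairs. Replace each low pair by its dense subset $\Lambda$ of products of rank less than $r$. The sets $\Lambda H$ are irreducible and consist of matrices of rank less than $r$, so the induction hypothesis applies to them. Multiplying the resulting sets on the left by the sets $H$ completes the list. ∎

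**Corollary 22.** From a stack graph one can compute a number $h$ such that each set $\mathcal T_s$ that is covered by finitely many equations is covered by at most $h$ of them.

*Proof.* Let $n=\sum_s d(s)$. Represent an edge $e:s\to s'$ by the $n\times n$ matrix with $M_e$ in block $(s',s)$ and zeros elsewhere. In the monoid generated by these matrices, the nonzero blocks $(s,s_0)$ are exactly the members of $\mathcal T_s$.

An equation on this block defines an intersection of basic sets, and zero blocks satisfy it. An irreducible set covered by finitely many such intersections lies in one of them, together with its hull. So one equation suffices for each of the sets in Proposition 21. ∎
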